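\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\Aan}{\mathbb A^1_{\mathrm{rig}}}
\newcommand{\Bs}{\mathfrak B}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\tr}{tr}

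\begin{document}
\title[The non-Archimedean Oka--Grauert principle]{The Oka--Grauert principle for non-Archimedean quasi-Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-Stein space over a complete non-Archimedean field. We prove that every vector bundle on the product of $X$ with the analytic affine line is pulled back from $X$. The rank and the characteristic are arbitrary. This settles the conjecture of Sigloch and Wendt that vector bundles on $X$ are classified by motivic homotopy classes of maps to a Grassmannian. The main step is a Runge approximation theorem for automorphisms of vector bundles, which we prove using tube algebras.
\end{abstract}

\maketitle

\section{Introduction}

Grauert's Oka principle classifies holomorphic vector bundles on a complex Stein space by homotopy classes of maps to a Grassmannian \cite{Gra}. A counterpart for smooth affine varieties was found in \cite{Mor,AHW}. It rests on Lindel's theorem that algebraic vector bundles on such varieties are $\A^1$-invariant \cite{Lin}. Sigloch \cite{Sig} built a motivic homotopy theory of rigid analytic varieties whose interval is the analytic affine line $\Aan$, and she classified line bundles on smooth quasi-Stein spaces in it. Following a proposal of Wendt, she conjectured the same classification in every rank, and she reduced this to an analytic version of Lindel's theorem.

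Let $K$ be a field that is complete for a non-trivial non-Archimedean absolute value, and let $X$ be a smooth quasi-Stein space over $K$. For instance, $X$ may be a smooth affinoid space or the analytification of a smooth affine variety. We prove that pull-back is a bijection
\[
\Vect_r(X)\cong\Vect_r(X\times\Aan)
\]
on isomorphism classes of vector bundles of any rank $r$. The conjecture of Sigloch and Wendt follows.

The case $r=1$ is due to Kerz, Saito and Tamme for affinoid spaces \cite{KST} and to Sigloch in general. In higher rank, the classical results concern affine spaces and polydiscs \cite{Gru,Lut}. The stable problem, for $K$-theory, is studied in \cite{KST} and more recently in \cite{DYZ,Kim}.

Two features of the non-Archimedean case get in the way of Grauert's proof by exhaustion. First, the closed unit disc is not contractible: there are smooth affinoid algebras $A$ and line bundles over $A\langle t\rangle$ that do not come from $A$ (see \cite{Ger} and \cite[Example 2]{KST}). Secondly, the usual Runge theorem fails for automorphisms, because an entire function without zeros is constant. We show that both defects can be controlled by shrinking the disc by a factor that is fixed in advance.

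The argument has a parallel in the work of Corti\~nas, Meyer and Mukherjee on analytic cyclic homology \cite[Sections 3, 4 and 8]{CMM}. They enlarge an algebra to tube algebras, in which a given ideal becomes divisible by a uniformiser. A Cuntz--Quillen recursion then converges, provided that each step is controlled by a single connection, because the rescaling absorbs the loss. Here the tower $A\langle t\rangle$, $t\mapsto\pi t$, plays the role of their analytically nilpotent extension. Our recursion is a Postnikov tower, and each step is controlled by a separability element with a fixed denominator. A tube algebra with a variable uniformiser then yields the approximation theorem. Cyclic homology itself is not used.

We also use Quillen's patching argument \cite{Qui}, Gromov's notion of a spray \cite{Gro}, and obstruction theory in $\A^1$-homotopy theory as developed in \cite{Mor,AF}. Finite projections to a polydisc and their discriminants already occur in the treatment of line bundles in \cite{KST}.

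\bigskip

The sections have the following content. Section~\ref{sec:prep} collects tools from $\A^1$-homotopy theory and rigid geometry.

Section~\ref{sec:coh} treats the cohomology of $A\langle t\rangle$ with coefficients in a strictly $\A^1$-invariant sheaf. In the degrees that we need, a fixed substitution $t\mapsto\pi^ct$ makes every class constant. Section~\ref{sec:disc} deduces the corresponding statements for vector bundles and their automorphisms.

Section~\ref{sec:runge} contains the Runge theorem. If $A'\to A$ has dense image and $\theta(t)$ is an automorphism over $A\langle t\rangle$ with $\theta(0)=1$, then there is an automorphism $\gamma$ over $A'[t]$ with
\[
\norm{\gamma^{-1}\theta(\pi^ct)-1}\le\varepsilon.
\]
The exponent $c$ depends on $\varepsilon$, but not on $\theta$. In Section~\ref{sec:main}, this allows us to glue trivialisations along an exhaustion of $X\times\Aan$.

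\subsection{Some notation}

Fix $\pi\in K$ with $0<|\pi|<1$, and let $k$ be the prime field of $K$. An affinoid algebra $A$ is \emph{smooth} if $A\otimes_KK'$ is regular for all finite extensions $K'/K$. Its ring of power-bounded elements is $A^\circ$.

In Sections \ref{sec:prep}--\ref{sec:disc} we work with schemes. If $X=\Spec A$, then $X\times\D^N$ denotes $\Spec A\langle s_1,\dots,s_N\rangle$. A subscript $\sigma$ denotes the open subscheme where $\sigma$ is invertible. For $a\in A^\circ$, let $[a]$ be the endomorphism $s\mapsto as$ of $X\times\D^N$ over $X$. Thus $[0]$ factors through the zero section. Cohomology is always Nisnevich cohomology.

\section{Preparations}\label{sec:prep}

\subsection{Cohomology of regular schemes}

We call a $k$-scheme \emph{pro-smooth} if it is regular, Noetherian, finite-dimensional, and a cofiltered limit of smooth $k$-schemes along affine maps. By Popescu's theorem \cite[Tag 07GC]{Sta}, the spectrum of any regular Noetherian $k$-algebra of finite dimension is pro-smooth. Separated \'etale schemes of finite type over pro-smooth schemes are again pro-smooth. A Nisnevich sheaf on smooth $k$-schemes extends to pro-smooth schemes by taking colimits, and this commutes with cohomology.

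Let $M$ be a \emph{strictly $\A^1$-invariant} sheaf of Abelian groups, that is, $H^*(Y\times\A^1,M)=H^*(Y,M)$ for smooth $Y$. If $Z\subseteq Y$ is cut out transversally by $n$ functions, then homotopy purity gives
\begin{equation}\label{eq:purity}
H^q_Z(Y,M)\cong H^{q-n}(Z,M_{-n}),
\end{equation}
where $M_{-n}$ is the $n$-fold contraction of $M$. This is natural for maps that preserve the $n$ functions (see \cite{MV} and \cite[Chapter 5]{Mor}).

\begin{definition}
Let $A$ be a smooth affinoid algebra and $\U$ a finite open cover of $\Spec A$. A \emph{$\U$-form} of $M$ is a Nisnevich sheaf $\M$ on pro-smooth $A$-schemes whose restriction to $U$-schemes is isomorphic to $M$ for each $U\in\U$.
\end{definition}

The cohomology of $\M$, with or without supports, is $\A^1$-invariant by the Mayer--Vietoris sequence.

\begin{lemma}\label{lem:purity}
Let $Y$ be pro-smooth and $Z\subseteq Y$ a closed subscheme.
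\begin{enumerate}
\item $H^q_Z(Y,M)=0$ if $q$ is less than the codimension of $Z$.
\item Every class in $H^q(Y,M)$ comes from a class with support in a closed subset of codimension at least $q$.
\item Let $Y'\to Y$ be flat with $Y'$ pro-smooth and $Z\times_YY'\cong Z$. Then $H^*_Z(Y,M)\cong H^*_Z(Y',M)$.
\end{enumerate}
The same holds for $\U$-forms.
\end{lemma}

\begin{proof}
Let $O$ be a local ring of $Y$, with residue field $\kappa$ and regular parameters $x_1,\dots,x_n$. Write $O$ as a filtered colimit of local rings of smooth schemes that contain the $x_j$. In each of them, the $x_j$ are part of a regular system of parameters, because this is so in $O$. By \eqref{eq:purity}, the cohomology of $O$ with support in the closed point is $M_{-n}(\kappa)$, concentrated in degree $n$. This is natural for local homomorphisms that send $x_1,\dots,x_n$ to a regular system of parameters.

The coniveau spectral sequence now shows that $H^*_Z(Y,M)$ is the cohomology of a complex whose $n$th term is the sum of $M_{-n}(\kappa(y))$ over the points $y\in Z$ of codimension $n$ in $Y$. This gives (1) and (2). In (3), the maps of local rings at points of $Z$ preserve residue fields and regular systems of parameters, so the two complexes agree. The argument only involves local rings, so it applies to $\U$-forms.
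\end{proof}

\subsection{Pushing forward along \'etale covers}

A general $M$ has no transfers. The following substitute suffices for us. Let $f\colon Y'\to Y$ be a finite \'etale map of pro-smooth schemes, and let $Y''$ be the complement of the diagonal in $Y'\times_YY'$. The \emph{double locus} of a closed subset $Z'\subseteq Y'$ is $\pr_1^{-1}(Z')\cap\pr_2^{-1}(Z')\subseteq Y''$.

\begin{lemma}\label{lem:push}
Assume that the double locus of $Z'$ has codimension at least $i+2$. Then there is a map
\[
f_*\colon H^i_{Z'}(Y',M)\to H^i_{f(Z')}(Y,M).
\]
It commutes with flat base change in $Y$, is additive for disjoint unions $Y'=Y_1'\sqcup Y_2'$, and is the identity if $f$ is.
\end{lemma}

\begin{proof}
Let $W\subseteq Y$ be the image of the double locus. By Lemma~\ref{lem:purity}(1), removing $W$ does not change $H^i_{f(Z')}(Y,M)$. Over $Y\setminus W$, the map $Z'\to Y$ is a finite monomorphism, hence a closed immersion. There $f^{-1}(f(Z'))$ is the disjoint union of $Z'$ and another closed subscheme. Removing the latter and applying Lemma~\ref{lem:purity}(3), we get
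\[
H^i_{Z'\setminus f^{-1}W}(Y'\setminus f^{-1}W,M)\cong H^i_{f(Z')\setminus W}(Y\setminus W,M).
\]
This defines $f_*$. The three properties are clear over $Y\setminus W$. They hold over $Y$ by Lemma~\ref{lem:purity}(1).
\end{proof}

We say that $M$ has \emph{\'etale transfers} if there are maps $f_*\colon H^i(Y',M)\to H^i(Y,M)$ with these three properties for all finite \'etale $f$ and all $i$. The Milnor and Milnor--Witt $K$-theory sheaves $K_n^M$ and $K_n^{MW}$ have \'etale transfers, because their cohomology is represented by motivic spectra (see \cite{Mor,Hoy}).

\subsection{The classifying space of vector bundles}\label{sec:classifying}

Fix $r\ge1$. Let $\Bs$ be the motivic localisation of $B\mathrm{GL}_r$ over $k$, extended to pro-smooth schemes by colimits. Let $\Bs_i$ be its $i$th Postnikov truncation.

An automorphism of a projective $R$-module $P$ is \emph{polynomially null-homotopic} if it equals $\theta(1)$ for some $\theta(\lambda)\in\Aut(P\otimes R[\lambda])$ with $\theta(0)=1$. We use three known facts.

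\begin{itemize}
\item[(B1)] Let $Y=\Spec R$ be pro-smooth. Then $\Bs(Y)$ is the realisation of the simplicial groupoid of rank $r$ projective modules over $R[\Delta^\bullet]$. Hence $\pi_0\Bs(Y)=\Vect_r(R)$, and $\pi_1(\Bs(Y),P)$ is the quotient of $\Aut(P)$ by the polynomially null-homotopic automorphisms. For smooth $R$, this follows from \cite[Theorems 5.1.3 and 5.2.3]{AHW}, and it passes to filtered colimits.
\item[(B2)] The sheaf $\Bs$ is connected, and the determinant identifies $\pi_1\Bs$ with $\mathbb G_m=K_1^M$. All $\pi_i\Bs$ are strictly $\A^1$-invariant. The sheaf $\pi_2\Bs$ is $0$ for $r=1$, $K_2^{MW}$ for $r=2$, and $K_2^M$ for $r\ge3$. See \cite[Chapters 6 and 7]{Mor}, and \cite{HK} for finite $k$.
\item[(B3)] The Nisnevich topos of a pro-smooth $Y$ has homotopy dimension at most $\dim Y$ \cite[Theorem 3.18]{CM}. So $\Bs(Y)\to\Bs_i(Y)$ is injective on $\pi_0$ for $i\ge\dim Y$, and on $\pi_1$ for $i>\dim Y$.
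\end{itemize}

\subsection{Sprays and charts}

Let $A$ be a smooth affinoid domain of dimension $d$ and $X=\Spec A$. The next lemma is a version of the tubular neighbourhoods of Kiehl and Elkik \cite{Kie,Elk}.

\begin{lemma}\label{lem:spray}
There is an analytic map $\rho\colon X\times\D^m\to X$ with $\rho(p,0)=p$ and the following property. For each closed point $p$, with residue field $\kappa$, the map $\rho(p,\cdot)\colon\D^m_\kappa\to X_\kappa$ is a smooth map of rigid spaces.
\end{lemma}

\begin{proof}
Write $A=K\langle y_1,\dots,y_m\rangle/I$. Let $g$ be a column of generators of $I$ and $J$ its Jacobian matrix. By smoothness, $I/I^2\to A^m$ is split injective. So there is a matrix $H$ over $K\langle y\rangle$ with $g\equiv JHg\bmod I^2$.

Consider the Newton map $\nu(y)=y-H(y)g(y)$ on power-bounded $m$-tuples in $A\langle u_1,\dots,u_m\rangle$. There is a constant $C$ with $\norm{g(\nu(y))}\le C\norm{g(y)}^2$ whenever $\norm{g(y)}$ is small. Let $\bar y$ be the image of $y$ in $A$, and let $\eta\in K^\times$ be small. The iterates of $\nu$ starting at $\bar y+\eta u$ converge to a zero of $g$. This defines $\rho$, and $\rho(p,0)=p$.

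Along $X$, the derivative of $\nu$ is $1-HJ$, a projection onto the tangent bundle $\ker J$. So $\partial\rho/\partial u$ equals $\eta(1-HJ)$ at $u=0$, which maps onto the tangent bundle. The locus where $\partial\rho/\partial u$ is not surjective is closed and misses $u=0$. Hence its ideal contains an element of $1+(u)$. This element is invertible on a smaller polydisc, and we rescale $u$ accordingly.
\end{proof}

Let $B=K\langle x_1,\dots,x_d\rangle\to A$ be finite and injective. Since both rings are regular, $A$ is a projective $B$-module, say of rank $n$.

\begin{definition}
A \emph{chart} consists of such a map and an element $z\in A^\circ$ whose characteristic polynomial $F\in B[T]$ has non-zero discriminant $\delta$.
\end{definition}

The coefficients of $F$ and the element $\delta$ lie in $B^\circ$, as one checks pointwise. The algebra $A_\delta=B_\delta[T]/(F)$ is finite \'etale over $B_\delta$. Write
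\begin{equation}\label{eq:bezout}
F(T)=(T-z)\sum_{l=0}^{n-1}b_lT^l,\qquad a=F'(z)=\sum_{l=0}^{n-1}b_lz^l.
\end{equation}
Then $a,b_l\in A^\circ$, and $a$ is invertible in $A_\delta$. The tensor $\sum b_l\otimes z^l$ is $a\otimes1$ times the separability idempotent of $A_\delta$ over $B_\delta$.

\begin{lemma}\label{lem:chart}
For each closed point $p\in X$, there is a chart with $\delta(p)\ne0$.
\end{lemma}

\begin{proof}
Take a Noether normalisation $x_1,\dots,x_d\in A^\circ$, and take $y_1,\dots,y_d\in A^\circ$ whose differentials form a basis at $p$. For $\eta\in K$ with $|\eta|<1$, the elements $x_j+\eta y_j$ have the same reductions as the $x_j$. So they also define a finite map \cite[6.3.5]{BGR}, which is injective for reasons of dimension. For all but finitely many $\eta$, this map is unramified at $p$, hence generically separable. A primitive element then gives some chart, with discriminant $\delta_0\neq0$.

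For small $u\in K^m$, the endomorphism $\rho(\cdot,u)^*$ of $A$ is close to the identity in operator norm, so it is an automorphism. It carries our chart to one whose discriminant takes the value $\delta_0(\rho(p,u))$ at $p$. Since $\rho(p,\cdot)$ is flat, this is a non-zero power series in $u$. So it is non-zero at some small $u\in K^m$.
\end{proof}

\section{Cohomology of shrinking discs}\label{sec:coh}

This section is devoted to the following linear version of our problem.

\begin{theorem}\label{thm:coh}
Let $A$ be a smooth affinoid algebra, $X=\Spec A$, and $\U$ a finite open cover of $X$. There is $c\in\N$ with the following property. Let $\M$ be a $\U$-form of a strictly $\A^1$-invariant sheaf $M$. Assume that
\begin{equation}\label{eq:range}
i\ge2,\qquad\text{or}\qquad i=1\text{ and $M$ has \'etale transfers.}
\end{equation}
Then $[\pi^c]^*=[0]^*$ on $H^i(X\times\D,\M)$.
\end{theorem}

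We may assume that $A$ is a domain. We first treat polydiscs and classes supported on a divisor of $X$. Then we use a chart to move a class from $X\times\D$ to a polydisc and back.

\subsection{Polydiscs and supports}

\begin{lemma}\label{lem:polydisc}
Let $T_n=K\langle x_1,\dots,x_n\rangle$. Then $H^i(\Spec T_n,M)=0$ for $i\ge1$.
\end{lemma}

\begin{proof}
This is clear for $n=0$. By Lemma~\ref{lem:purity}(2), a given class is supported on $V(h)$ for some $h\ne0$. After an automorphism of $T_n$, we may take $h$ to be a Weierstrass polynomial in $T_{n-1}[x_n]$ \cite[5.2]{BGR}. The map $T_{n-1}[x_n]\to T_n$ is flat and an isomorphism modulo $h$. By Lemma~\ref{lem:purity}(3), the class comes from $T_{n-1}[x_n]$, and hence from $T_{n-1}$. Now use induction.
\end{proof}

\begin{lemma}\label{lem:dilate}
Let $\sigma\in A^\circ$ and $Y=X\times\D^N$, and let $i\ge0$.
\begin{enumerate}
\item If $\xi\in H^i(Y,\M)$ vanishes on $Y_\sigma$, then $[\sigma]^*\xi=[0]^*\xi$.
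\item If $\xi\in H^i(Y_\sigma,\M)$, then $[\sigma]^*\xi-[0]^*\xi$ extends to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the localisation sequence, both claims follow if $[\sigma]^*=[0]^*$ on cohomology with support in $V(\sigma)$.

Let $R=A\langle s\rangle$. Let $\widehat R$ and $C$ be the $\sigma$-adic completions of $R$ and $R[\lambda]$. They are regular Noetherian rings of finite dimension. By Lemma~\ref{lem:purity}(3) and $\A^1$-invariance, $R\to\widehat R$ and $R\to C$ induce isomorphisms on cohomology with support in $V(\sigma)$. Therefore, the two evaluations $C\to\widehat R$ at $\lambda=0$ and $\lambda=1$ induce the same map.

The substitution $s\mapsto\lambda\sigma s$ converges $\sigma$-adically and defines an $A$-algebra homomorphism $R\to C$. Its composites with the two evaluations are $[0]$ and $[\sigma]$, followed by $R\to\widehat R$. The claim follows.
\end{proof}

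\subsection{Transfer to a polydisc}

\begin{proposition}\label{pro:transfer}
Fix a chart, with $\delta$ and $a$ as above, and assume \eqref{eq:range}. Then $[\delta^2a]^*=[0]^*$ on $H^i(X\times\D,M)$.
\end{proposition}

\begin{proof}
Let $\xi\in H^i(X\times\D,M)$. Choose $\rho$ as in Lemma~\ref{lem:spray}. Let $N=(m+1)n$, with coordinates $s_{jl}$ on $\D^N$ for $0\le j\le m$ and $0\le l<n$. Put $\ell_j(p,s)=\sum_ls_{jl}z(p)^l$ and define
\[
\Psi\colon X\times\D^N\to X\times\D,\qquad
\Psi(p,s)=\bigl(\rho(p,\ell_1,\dots,\ell_m),\ \ell_0\bigr).
\]
Let $Y=\Spec B\langle s\rangle$ and $Y'=(X\times\D^N)_\delta$. The chart gives a finite \'etale map $f\colon Y'\to Y_\delta$. Let $\xi'$ be the restriction of $\Psi^*\xi$ to $Y'$.

We first define $f_*\xi'$. If $i=1$, we use the \'etale transfer. Let $i\ge2$. Lift $\xi$ to a class with support in a closed subset $Z$ of codimension at least $i$. Then $\xi'$ has support in $Z'=\Psi^{-1}(Z)\cap Y'$. We claim that the double locus of $Z'$ has codimension at least $2i\ge i+2$, so that Lemma~\ref{lem:push} applies.

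Let $X''$ be the complement of the diagonal in $X_\delta\times_{\Spec B}X_\delta$. The fibre of $Y''\to X''$ over a closed point $(p_1,p_2)$ is a polydisc $\D^N_\kappa$. Since $z(p_1)\ne z(p_2)$, the $2(m+1)$ linear forms $\ell_j(p_1,\cdot)$ and $\ell_j(p_2,\cdot)$ are independent. By Lemma~\ref{lem:spray}, the map
\[
\bigl(\Psi(p_1,\cdot),\Psi(p_2,\cdot)\bigr)\colon\D^N_\kappa\to(X\times\D)_\kappa\times(X\times\D)_\kappa
\]
of rigid spaces is smooth. The fibre of the double locus is the preimage of $Z\times Z$, so it has dimension at most $N-2i$. Closed points of $Y''$ lie over closed points of $X''$, and $\dim X''\le d$. Hence the double locus has dimension at most $d+N-2i$ at each closed point. This proves the claim.

Next we compute the pull-back of $f_*\xi'$ along a suitable line. Let $q\colon Y''\to Y'$ be the first projection. Base change along $f$ and additivity give
\begin{equation}\label{eq:sheets}
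f^*f_*\xi'=\xi'+\zeta,\qquad\zeta=q_*\pr_2^*\xi'.
\end{equation}
Let $b\in(A^\circ)^N$ have entries $b_{0l}=b_l$ from \eqref{eq:bezout} and $b_{jl}=0$ for $j>0$. Consider the two flat maps
\[
\tau,\tau_0\colon(X\times\D^N\times\D)_\delta\to Y',\qquad
\tau(p,s,t)=(p,s+tb(p)),\quad\tau_0(p,s,t)=(p,s).
\]
On $X''$, the difference $z(p_2)-z(p_1)$ is invertible, so $\sum_lb_l(p_1)z(p_2)^l=0$ by \eqref{eq:bezout}. Hence
\[
\Psi(p_2,s+tb(p_1))=\Psi(p_2,s)
\]
as morphisms. The base changes of $q$ along $\tau$ and $\tau_0$ are therefore the same cover, carrying the same class with the same support. It follows that $\tau^*\zeta=\tau_0^*\zeta$.

Now restrict to $s=0$. Let $h\colon(X\times\D)_\delta\to Y'$ be the map $h(p,t)=(p,tb(p))$. We have just shown that $h^*\zeta$ is pulled back from $X_\delta$. Moreover, $\Psi h(p,t)=(p,a(p)t)$. So \eqref{eq:sheets} gives
\begin{equation}\label{eq:line}
(fh)^*f_*\xi'=[a]^*\xi+(\text{a class from }X_\delta)\qquad\text{on }(X\times\D)_\delta.
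\end{equation}

By Lemma~\ref{lem:dilate}(2) for $B$, the class $([\delta]^*-[0]^*)f_*\xi'$ extends to $Y$. So it is zero by Lemma~\ref{lem:polydisc}. The map $fh$ commutes with $[\delta]$ and $[0]$. Applying $[\delta]^*-[0]^*$ to \eqref{eq:line} thus shows that $[\delta a]^*\xi-[0]^*\xi$ vanishes on $(X\times\D)_\delta$. Lemma~\ref{lem:dilate}(1) now gives $[\delta^2a]^*\xi=[0]^*\xi$.
\end{proof}

\subsection{Patching}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:coh}}]
Fix a chart and an element $\sigma\in A^\circ$ such that $X_\sigma$ lies in a member of $\U$. Put $e=\sigma^2\delta^2a$. We first show that
\begin{equation}\label{eq:e}
[e]^*=[0]^*\qquad\text{on }H^i(X\times\D,\M).
\end{equation}
Let $\xi$ be a class in this group, and identify $\M$ with $M$ over $X_\sigma$. By Lemma~\ref{lem:dilate}(2) for $M$, the restriction of $[\sigma]^*\xi-[0]^*\xi$ to $(X\times\D)_\sigma$ extends to a class in $H^i(X\times\D,M)$. Proposition~\ref{pro:transfer} for that class shows that $[\sigma\delta^2a]^*\xi-[0]^*\xi$ vanishes on $(X\times\D)_\sigma$. Then Lemma~\ref{lem:dilate}(1) gives \eqref{eq:e}.

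Write $\xi(\cdot)$ for the pull-back of $\xi$ along a substitution for $t$, and let
\[
\mathfrak a=\{v\in A^\circ:\xi(t'+vt)=\xi(t')\text{ over }A\langle t',t\rangle\}.
\]
The substitutions $t\mapsto wt$ for $w\in A^\circ$ and $t'\mapsto t'+vt$ show that $\mathfrak a$ is an ideal of $A^\circ$. A chart of $A$ induces a chart of $A\langle t'\rangle$ with the same $\delta$ and $a$. Applying \eqref{eq:e} to the class $\xi(t'+t)$ over $A\langle t'\rangle\langle t\rangle$ gives $e\in\mathfrak a$.

By Lemma~\ref{lem:chart}, the elements $e$ for the various charts and $\sigma$ have no common zero in $X$. So some power $\pi^c$ is an $A^\circ$-linear combination of finitely many of them. This $c$ depends only on $A$ and $\U$, and $\pi^c\in\mathfrak a$. Finally, put $t'=0$.
\end{proof}

\section{Bundles and automorphisms on discs}\label{sec:disc}

We now apply Theorem~\ref{thm:coh} once for each stage of the Postnikov tower of $\Bs$. The first part of the next proposition is related to \cite[Question 3]{KST}, which asks for an exponent that does not depend on $P$. We do not need that uniformity.

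\begin{proposition}\label{pro:disc}
Let $A$ be a smooth affinoid algebra and $P$ a finitely generated projective $A$-module. There is $c\in\N$ such that the following hold.
\begin{enumerate}
\item If $Q$ is a finitely generated projective $A\langle t\rangle$-module with $Q/tQ\cong P$, then $[\pi^c]^*Q\cong P\otimes A\langle t\rangle$.
\item If $\theta\in\Aut(P\otimes A\langle t\rangle)$ satisfies $\theta(0)=1$ and $\det\theta=1$, then $\theta(\pi^ct)$ is polynomially null-homotopic.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $A$ is a domain of dimension $d$ and that $P$ has rank $r\ge1$. Let $\U$ be a finite open cover on which $P$ is trivial, and let $c_0$ be the exponent from Theorem~\ref{thm:coh}. Let $Y=\Spec A\langle t\rangle$. The homotopy sheaf $\M_i=\pi_i(\Bs,P)$ is a $\U$-form of $\pi_i\Bs$. The fibre of $\Bs_i\to\Bs_{i-1}$ at $P$ is the Eilenberg--Mac Lane object $K(\M_i,i)$.

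(1) Identify $Q/tQ$ with $P$. Suppose that there is a path $\omega$ from $P$ to $Q$ in $\Bs_{i-1}(Y)$; this holds for $i=1$. After composing $\omega$ with the inverse of the loop $[0]^*\omega$, we may assume that this loop is trivial. The pair $(Q,\omega)$ is a section of the fibre above. So it defines a class in $H^i(Y,\M_i)$, and $[0]^*$ kills this class. Condition \eqref{eq:range} holds because $\pi_1\Bs=K_1^M$. Hence $[\pi^{c_0}]^*$ kills the class as well, and $[\pi^{c_0}]^*Q$ is homotopic to $P$ in $\Bs_i(Y)$. We repeat this for $i=1,\dots,d+1$. Then (B3) and (B1) give the claim with $c=(d+1)c_0$.

(2) View $\theta$ as a loop at $P$ in $\Bs(Y)$. It is trivial in $\Bs_1(Y)$ because $\det\theta=1$. Suppose that it is trivial in $\Bs_{i-1}(Y)$ for some $i\ge2$. Then its image in $\pi_1\Bs_i(Y)$ comes from a class $\xi\in H^{i-1}(Y,\M_i)$. Since $\theta(0)=1$, we may replace $\xi$ by $\xi-[0]^*\xi$. Condition \eqref{eq:range} holds in degree $i-1$, where for $i=2$ we use the description of $\pi_2\Bs$ in (B2). So $[\pi^{c_0}]^*\xi=0$, and $\theta(\pi^{c_0}t)$ is trivial in $\Bs_i(Y)$. We repeat this for $i=2,\dots,d+2$ and conclude by (B3) and (B1).
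\end{proof}

\section{Tube algebras and Runge approximation}\label{sec:runge}

Let $P$ be a finitely generated projective module over an affinoid algebra $A$. We equip $\End(P)$ with the operator norm for a complete non-Archimedean module norm on $P$, and $\End(P)\langle t\rangle$ with the Gauss norm. For $\varepsilon<1$, the elements within $\varepsilon$ of $1$ form a group. This section proves the following approximation theorem.

\begin{theorem}\label{thm:runge}
Let $A$ be a smooth affinoid algebra and $A'\to A$ a homomorphism of commutative $K$-algebras with dense image. Let $P'$ be a finitely generated projective $A'$-module, $P=P'\otimes_{A'}A$, and $0<\varepsilon<1$. There is $c\in\N$ with the following property. For each $\theta\in\Aut(P\otimes A\langle t\rangle)$ with $\theta(0)=1$, there is $\gamma\in\Aut(P'\otimes A'[t])$ with $\gamma(0)=1$ and
\[
\norm{\gamma^{-1}\theta(\pi^ct)-1}\le\varepsilon.
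\]
\end{theorem}

\begin{remark}
The exponent must depend on $\varepsilon$. If $A'=A=P=K$ and $\theta=1+\pi t$, then $\gamma=1$ is the only candidate.
\end{remark}

We begin with polynomially null-homotopic automorphisms. Products of elementary matrices are easy to approximate. But $P$ may have no free summand, and in rank two a null-homotopic matrix need not be a product of elementary ones. A tube algebra avoids both problems.

\begin{proposition}\label{pro:tube}
Let $R$ be a smooth affinoid algebra and $S\to R$ a homomorphism of commutative $K$-algebras with dense image. Let $P$ be a finitely generated projective $S$-module. Every polynomially null-homotopic automorphism of $P\otimes_SR$ lies in the closure of the image of $\Aut(P)$.
\end{proposition}

\begin{proof}
Let $\theta(\lambda)$ be an automorphism over $R[\lambda]$ with $\theta(0)=1$. We must approximate $\theta(1)$. Write $P$ as the image of an idempotent matrix $e$ over $S$. By Popescu's theorem, the image of $e$ in $R$ and the automorphism $\theta(\lambda)$ are defined over a smooth $k$-algebra $C$ with a map $C\to R$. We keep the same notation over $C$, where we may also assume $\theta(0)=1$.

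Let $E$ be the coordinate ring of the $k$-scheme of idempotent matrices of the size of $e$. It is smooth because idempotents lift modulo nilpotent ideals. Let $\mathcal P$ be the universal projective $E$-module. Generators of $C$ give a presentation $C=T/J$ with $T=E[z_1,\dots,z_N]$. Form the tube algebra with a variable uniformiser $y$,
\[
O=\sum_{j\ge0}y^{-j}J^j[y]\subseteq T[y,y^{-1}].
\]
This is the coordinate ring of the deformation to the normal bundle of a smooth pair. So it is smooth over $k$, and
\[
O[y^{-1}]=T[y,y^{-1}],\qquad O/yO=\bigoplus_{j\ge0}J^j/J^{j+1}.
\]
Let $\widehat O$ be its $y$-adic completion. Since $C$ is smooth, the inclusion $C\to O/yO$ lifts to $C\to\widehat O$. The projective modules $(\mathcal P\otimes_EC)\otimes_C\widehat O$ and $\mathcal P\otimes_E\widehat O$ agree modulo $y$, and this identification lifts to an isomorphism. So $\theta(\lambda)$ gives an automorphism $\widehat\theta(\lambda)$ of $\mathcal P\otimes_E\widehat O[\lambda]$ with
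\[
\widehat\theta(0)=1,\qquad\widehat\theta(\lambda)\equiv\theta(\lambda)\bmod y.
\]

Glue $\mathcal P\otimes O[y^{-1}][\lambda]$ and $\mathcal P\otimes\widehat O[\lambda]$ along the automorphism $\widehat\theta(\lambda/y)$, which is defined over $\widehat O[y^{-1}][\lambda]$. The map $O[\lambda]\to\widehat O[\lambda]$ is flat and an isomorphism modulo $y$. So formal glueing \cite[Tag 05ES]{Sta} gives an $O[\lambda]$-module, which is finitely generated projective by faithfully flat descent. Its restriction to $\lambda=0$ is $\mathcal P\otimes O$. By Lindel's theorem \cite{Lin}, it is isomorphic to $\mathcal P\otimes O[\lambda]$, and we may choose the isomorphism to be the identity at $\lambda=0$. This means that
\[
\widehat\theta(\lambda/y)=\alpha(\lambda)\beta(\lambda),
\]
with automorphisms $\alpha$ over $O[y^{-1}][\lambda]$ and $\beta$ over $\widehat O[\lambda]$ such that $\alpha(0)=\beta(0)=1$.

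Now put $\lambda=y$. The automorphism
\[
\Gamma=\alpha(y)=\widehat\theta(1)\beta(y)^{-1}
\]
and its inverse are defined over both $O[y^{-1}]$ and $\widehat O$. Hence they are defined over $O$. Since $\beta(y)\equiv1\bmod y$, we have $\Gamma\equiv\theta(1)\bmod y$.

The quotient map $T[y,y^{-1}]\to C[y,y^{-1}]$ sends $O$ into $C[y]$. So the image of $\Gamma$ over $C$ is a polynomial in $y$ with constant term $\theta(1)$. For $\eta\in K^\times$, let $\Gamma_\eta$ be the automorphism over $T\otimes_kK$ obtained by putting $y=\eta$. Its image over $R$ tends to $\theta(1)$ as $\eta\to0$.

Fix a small $\eta$. The entries of $\Gamma_\eta$ are polynomials over $K$ in the entries of the universal idempotent and in $z_1,\dots,z_N$. Send the universal idempotent to $e$. Send each $z_j$ to an element of $S$ whose image is close to the image of $z_j$ in $R$. This gives a homomorphism $T\otimes_kK\to S$, which maps $\Gamma_\eta$ to an automorphism of $P$ as close to $\theta(1)$ as we wish.
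\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:runge}}]
We first remove the determinant. Components of $\Spec A$ on which $P$ vanishes play no role in this step, so assume that $P$ has positive rank everywhere. Then there are endomorphisms $\nu_1,\dots,\nu_q$ of $P$ that factor through $A$ and satisfy $\sum\tr\nu_j=1$. For small $w\in A\langle t\rangle$, put
\[
\mu(w)=\prod_{j=1}^q(1+w_j\nu_j),\qquad w_j=w\Bigl(1+w\sum_{l<j}\tr\nu_l\Bigr)^{-1}.
\]
Since $\det(1+w_j\nu_j)=1+w_j\tr\nu_j$, the determinants telescope to $\det\mu(w)=1+w$. And $\norm{\mu(w)-1}\le C\norm w$ for a constant $C$.

The element $\det\theta$ is a unit of $A\langle t\rangle$ with constant term $1$. Restricting to the fibres over closed points shows that its coefficients have supremum norm at most $1$. The supremum norm is a Banach norm on $A$ because $A$ is reduced \cite[6.2.4]{BGR}. So there is $c_1$, independent of $\theta$, such that $w=\det\theta(\pi^{c_1}t)-1$ satisfies $\norm{\mu(w)-1}\le\varepsilon$. Then
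\[
\theta(\pi^{c_1}t)=\theta_1\,\mu(w),\qquad\theta_1(0)=1,\quad\det\theta_1=1.
\]

By Proposition~\ref{pro:disc}(2), there is $c_2$, independent of $\theta$, such that $\theta_1(\pi^{c_2}t)$ is polynomially null-homotopic. Apply Proposition~\ref{pro:tube} to $A'[t]\to A\langle t\rangle$. We get $\gamma_1\in\Aut(P'\otimes A'[t])$ such that $\gamma_1^{-1}\theta_1(\pi^{c_2}t)$ is within $\varepsilon$ of $1$. Evaluating at $t=0$ shows that $\gamma_1(0)$ is within $\varepsilon$ of $1$ as well. The substitution $t\mapsto\pi^{c_2}t$ does not increase $\norm{\mu(w)-1}$. So $\gamma=\gamma_1\gamma_1(0)^{-1}$ and $c=c_1+c_2$ have the required properties.
\end{proof}

\section{Homotopy invariance and classification}\label{sec:main}

From now on, spaces and products are rigid analytic. A space $X$ is \emph{quasi-Stein} if it has an admissible cover by affinoid spaces $X_1\subseteq X_2\subseteq\dotsb$ such that each restriction map $\mathcal O(X_{m+1})\to\mathcal O(X_m)$ has dense image. Let $\D(R)$ be the closed disc of radius $R\in|K^\times|$.

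\begin{theorem}\label{thm:main}
Let $X$ be a smooth quasi-Stein space over $K$. Let $\E$ be a vector bundle on $X\times\Aan$ and $\E_0$ its restriction to $X\times\{0\}$. Then there is an isomorphism $\pr_X^*\E_0\cong\E$ that is the identity on $X\times\{0\}$.
\end{theorem}

\begin{proof}
Let $A_m=\mathcal O(X_m)$ and $P_m=\E_0(X_m)$. Call an isomorphism $\pr_X^*\E_0\to\E$ over $X_m\times\D(R)$ a \emph{trivialisation} if it is the identity at $t=0$. Trivialisations exist for all $m$ and $R$. Indeed, let $c$ be the exponent of Proposition~\ref{pro:disc} for $A_m$ and $P_m$. Apply part (1) to $\E$ on $X_m\times\D(|\pi|^{-c}R)$, and then correct the isomorphism by its value at $t=0$.

The affinoid spaces $Y_m=X_m\times\D(|\pi|^{-m})$ form an admissible cover of $X\times\Aan$. Choose $0<\varepsilon_m<1$ so small that an endomorphism of $\pr_X^*\E_0$ of norm at most $\varepsilon_m$ on $Y_m$ has norm at most $2^{-m}$ on each $Y_l$ with $l\le m$. Let $c_m$ be the exponent of Theorem~\ref{thm:runge} for $A_{m+1}\to A_m$, $P_{m+1}$ and $\varepsilon_m$. Choose an increasing sequence of radii $R_m\ge|\pi|^{-m-c_m}$.

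We construct trivialisations $\varphi_m$ over $X_m\times\D(R_m)$ with
\begin{equation}\label{eq:close}
\norm{\varphi_{m+1}^{-1}\varphi_m-1}\le\varepsilon_m\qquad\text{on }Y_m.
\end{equation}
Let $\varphi_1$ be arbitrary. Given $\varphi_m$, choose any trivialisation $\psi$ over $X_{m+1}\times\D(R_{m+1})$. Then $\theta=\psi^{-1}\varphi_m$ is an automorphism over $X_m\times\D(R_m)$ with $\theta(0)=1$. Rescale this disc to the unit disc and apply Theorem~\ref{thm:runge}. We obtain $\gamma\in\Aut(P_{m+1}\otimes A_{m+1}[t])$ with $\gamma(0)=1$ such that $\gamma^{-1}\theta$ is within $\varepsilon_m$ of $1$ on $X_m\times\D(|\pi|^{c_m}R_m)$. This space contains $Y_m$. So $\varphi_{m+1}=\psi\gamma$ satisfies \eqref{eq:close}.

Fix $l$. By \eqref{eq:close}, the automorphisms $\varphi_l^{-1}\varphi_m$ for $m\ge l$ converge on $Y_l$ to an element within $2^{-l}$ of $1$. So the $\varphi_m$ converge on $Y_l$ to a trivialisation. These limits are compatible for different $l$, and they glue to the desired isomorphism.
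\end{proof}

Let $\mathrm{Gr}_r$ be the infinite Grassmannian of $r$-planes over $K$. Let $[\,\cdot\,,\cdot\,]_{\Aan}$ denote morphisms in the motivic homotopy category of smooth quasi-Stein spaces constructed in \cite{Sig}.

\begin{corollary}[Conjecture of Sigloch and Wendt]
For every smooth quasi-Stein space $X$ over $K$ and every $r\ge1$, there is a natural bijection
\[
[X,\mathrm{Gr}_r]_{\Aan}\cong\Vect_r(X).
\]
\end{corollary}

\begin{proof}
By \cite[Theorem 2]{Sig}, such a bijection exists under two hypotheses. First, vector bundles of rank $r$ on the spaces in question admit finite trivialising covers. This is proved for quasi-Stein spaces in \cite{Sig}. Secondly, $\Vect_r(X)\to\Vect_r(X\times\Aan)$ is bijective for all these spaces. This map is injective because of the zero section, and it is surjective by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
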